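\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm,esint}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\renewcommand{\rho}{\varrho}
\newcommand{\pw}[2]{\boldsymbol{#1}^{#2}}
\newcommand{\bb}{\mathfrak b}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title[Everywhere regularity for porous medium systems]{Everywhere regularity and gradient blow-up\\ for porous medium systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that bounded weak solutions of the strongly coupled system
\[
\partial_tu-\Delta(|u|^{m-1}u)=\Div F
\]
are everywhere H\"older continuous, for all $m>0$, in all dimensions and for any number of components. Measurable coefficients are allowed. For $F=0$ we then show that $D(|u|^{m-1}u)$ is integrable to a power larger than $4$ if $m>1$, and H\"older continuous if $m$ is close to $1$. In contrast, for every $m<1$ this gradient can be unbounded in high dimensions, and for small $m$ already in the plane. The examples are sign-changing solutions of the fast diffusion equation.
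\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the regularity of solutions $u\colon\Omega_T\to\R^N$ to systems of the form
\begin{equation}\label{sys}
\partial_tu-\Div\big(a(x,t)D\pw um\big)=\Div F\quad\text{in }\Omega_T:=\Omega\times(0,T),
\end{equation}
where $\pw um:=|u|^{m-1}u$, $m>0$, $N\ge1$, and $\Omega\subset\R^n$ is a bounded domain, $n\ge2$. The matrix $a(x,t)\in\R^{n\times n}$ acts on the gradient of each component. The model case is the porous medium system
\begin{equation}\label{model}
\partial_tu=\Delta\pw um .
\end{equation}
We ask whether weak solutions are continuous, and how regular $D\pw um$ is.

So far, the regularity theory of this system has centred on higher integrability. Gianazza \& Schwarzacher \cite{GS} discovered the self-improving property of the gradient for non-negative solutions of equations. For systems, $D\pw um\in L^{2+\eps}$ was proved by B\"ogelein, Duzaar, Korte \& Scheven \cite{BDKS} in the interior and by Moring, Scheven, Schwarzacher \& Singer \cite{MSSS} up to the boundary. For $m<1$, and for local boundedness, see \cite{BDS,BDGL,Li}. The general vector fields admitted in \cite{BDKS,MSSS} allow discontinuous solutions, even stationary ones. The model system should behave better, as the $p$-Laplace system does by the theorems of Uhlenbeck \cite{U} and DiBenedetto \& Friedman \cite{DF}.

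For the scalar equation, H\"older continuity goes back to \cite{CF,DF}. It is also known for the diagonal system $\partial_tu=\Div(m|u|^{m-1}Du)$, see Liao \cite{L} and Kim \& Lee \cite{KL}. For $N\ge2$ this is not the system \eqref{model}, whose diffusion matrix is
\[
|u|^{m-1}\Big(I+(m-1)\frac{u\otimes u}{|u|^2}\Big).
\]
This matrix degenerates or blows up at $u=0$, and it couples the components at the highest order. Wiegner \cite{W} and Trokhimtchouk \cite{Tro} proved everywhere regularity for uniformly parabolic systems with such a coupling. To our knowledge, continuity of solutions to \eqref{model} has been open.

Gradient bounds have mainly been studied for non-negative scalar solutions. If $m>1$, the focusing solutions of Aronson \& Graveleau \cite{AG} show that $D u^m$ can be unbounded when $m$ is large, cf.\ \cite{AGV,V}. If $m$ is close to $1$, gradient bounds go back to B\'enilan, and Pimentel \& Santos \cite{PS} obtained improved regularity along the zero set by comparison with the heat equation. If $m<1$, positive solutions are smooth and satisfy gradient estimates \cite{DKV,BDGLS,SY}. We show that these gradient estimates do not survive a change of sign.

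\subsection{Statement of the results}

We assume that $a$ is measurable and that
\begin{equation}\label{ass}
a\xi\cdot\xi\ge\nu|\xi|^2,\qquad|a\xi|\le L|\xi|,\qquad F\in L^\sigma(\Omega_T,\R^{Nn})\ \text{ with }\sigma>n+2,
\end{equation}
for all $\xi\in\R^n$, where $0<\nu\le L$.

\begin{definition}
A map $u\in L^{m+1}(\Omega_T,\R^N)$ with $\pw um\in L^2(0,T;W^{1,2}(\Omega,\R^N))$ is a weak solution if \eqref{sys} holds in the sense of distributions. It vanishes on the lateral boundary if $\pw um\in L^2(0,T;W^{1,2}_0(\Omega,\R^N))$.
\end{definition}

As in \cite{MSSS}, the complement of $\Omega$ is called uniformly $2$-thick if there are $\gamma_o,\rho_o>0$ with
\[
\operatorname{cap}_2\big(\overline B_\rho(x)\setminus\Omega,B_{2\rho}(x)\big)\ge\gamma_o\operatorname{cap}_2\big(\overline B_\rho(x),B_{2\rho}(x)\big)
\quad\text{for }x\notin\Omega,\ 0<\rho<\rho_o .
\]
Our main result is a De Giorgi--Nash theorem for \eqref{sys}.

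\begin{theorem}\label{thm:holder}
Let $m>0$, assume \eqref{ass}, and let $u$ be a weak solution of \eqref{sys}. If $m\le\frac{n-2}{n+2}$, assume also that $u$ is bounded. Then $u$ is locally H\"older continuous. More precisely, there is $\alpha=\alpha(n,N,m,\nu,L,\sigma)\in(0,1)$ such that
\begin{equation}\label{holder}
|\pw um(x,t)-\pw um(x',t')|\le c\big(|x-x'|+|t-t'|^{1/2}\big)^\alpha
\end{equation}
on every compact set $K\subset\Omega_T$. The constant $c$ depends on the same data, on $K$, $\Omega_T$, $\|F\|_{L^\sigma}$, and on a bound for $|u|$ near $K$.

If $u$ vanishes on the lateral boundary and $\R^n\setminus\Omega$ is uniformly $2$-thick, then \eqref{holder} holds on compact subsets of $\overline\Omega\times(0,T)$, with $\alpha$ depending also on $\gamma_o$.
\end{theorem}

For the model system we can then replace the exponent $2+\eps$ of \cite{BDKS,MSSS} by $4+\eps$ in the interior.

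\begin{theorem}\label{thm:four}
Let $m>1$ and let $u$ be a weak solution of \eqref{model}. With $\alpha$ from Theorem~\ref{thm:holder},
\[
D\pw um\in L^s_{\rm loc}(\Omega_T,\R^{Nn})\quad\text{for }s=4+\frac{4\alpha}{(m+1)(1-\alpha)} .
\]
\end{theorem}

No fixed exponent larger than $4$ works for all $m>1$, see Remark~\ref{rem:sharp}. Near $m=1$ we obtain a Schauder estimate, which also holds across the set $\{u=0\}$.

\begin{theorem}\label{thm:grad}
For every $\beta\in(0,1)$ there is $\delta=\delta(n,N,\beta)>0$ with the following property. Let $|m-1|\le\delta$ and $a=I$, and let $F$ be bounded and $\beta$-H\"older continuous in $x$, uniformly in $t$. Then every weak solution of \eqref{sys} satisfies, locally in $\Omega_T$,
\[
|D\pw um(x,t)-D\pw um(x',t')|\le c\big(|x-x'|+|t-t'|^{1/3}\big)^\beta .
\]
\end{theorem}

The last result shows that a restriction on $m$ is needed for fast diffusion too, even if $N=1$.

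\begin{theorem}\label{thm:blow}
Let $n\ge2$ and $0<m<1$ satisfy
\[
\alpha_o:=\frac{200\,m}{n(1-m)^2}\le1 .
\]
Then there are $\alpha\in(0,\alpha_o)$, $A>0$ and a bounded scalar weak solution of \eqref{model} in $B_1\times(-1,1)$ with
\[
\pw um(x,0)=-A|\bar x|^\alpha .
\]
Here $\bar x=x$ if $n\ge5$, and $\bar x=(x_1,x_2)$ otherwise. Moreover, $D\pw um\notin L^s_{\rm loc}$ for some $s<\infty$.
\end{theorem}

For $n=2$ these examples lie in the range $m>\frac{n-2}n$, where non-negative solutions obey a Harnack inequality. For each fixed $m<1$, the best H\"older exponent of $u$ itself tends to $0$ as $n\to\infty$. Also, $\delta$ in Theorem~\ref{thm:grad} is at most of order $n^{-1/2}$.

Two questions are left open. We do not treat non-zero lateral boundary values, and we do not determine the exact set of $m$ for which $D\pw um$ is bounded.

\subsection{Technical novelties and plan of the paper}

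The components of $u$ are not known to satisfy De Giorgi's inequalities, but $|u|$ is a subsolution. This leads to an alternative in the spirit of \cite{U,DF}: either $\sup|u|$ drops by a fixed factor, or $u$ is close in the mean to a non-zero constant vector. The idea of using a scalar subsolution to force small energy is taken from the uniformly parabolic theory \cite{W,Tro}.

Closeness in the mean does not prevent $u$ from vanishing, so the system may still be degenerate in the second case. We therefore cut off the solution in the target space and split it along the eigenvectors of the frozen diffusion matrix. Each component then solves its own scalar equation, up to errors that are quadratic but lie outside the energy space. We control these errors by duality, using higher integrability for the adjoint equation.

Sections~\ref{sec:pre} and~\ref{sec:energy} contain the tools and the energy estimates. The alternative is treated in Section~\ref{sec:decay}, and Theorem~\ref{thm:holder} is proved in Section~\ref{sec:holder}. Section~\ref{sec:grad} contains the gradient estimates. Theorem~\ref{thm:four} rests on a pointwise interpolation in the manner of Hedberg \cite{H}, applied to the elliptic system for the time averages of $\pw um$. Theorem~\ref{thm:grad} uses Caffarelli's compactness method \cite{C} on intrinsic cylinders, whose height is set by the approximating affine map. In Section~\ref{sec:blow} we construct a self-similar solution in which a positive region collapses inside a negative one. As in \cite{AG}, the exponent is found by shooting.

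\section{Preliminaries}\label{sec:pre}

\subsection{Notation}

We use backward cylinders $Q_r(z_o):=B_r(x_o)\times(t_o-r^2,t_o)$ and omit the vertex if it is the origin. The mean value of $v$ over $Q_r$ is $(v)_r$. Suprema and infima are essential ones. Throughout,
\[
q:=\tfrac1m,\qquad v:=\pw um,\qquad\hat v:=v/|v|,\qquad V:=aDv+F,
\]
so that $u=\pw vq$ and $\partial_tu=\Div V$. Terms containing $\hat v$ are zero where $v=0$. We also refer to $v$ as the solution. For $r,\omega>0$, the map
\begin{equation}\label{scaling}
\tilde v(x,t):=\omega^{-1}v(x_o+rx,t_o+\omega^{q-1}r^2t)
\end{equation}
solves a system of the same type. Its inhomogeneity $\tilde F$ is $\frac r\omega F$ in the new variables, and
\[
\|\tilde F\|_{L^\sigma}=r^{1-\frac{n+2}\sigma}\omega^{-1-\frac{q-1}\sigma}\|F\|_{L^\sigma}.
\]
By the \emph{boundary case} we mean the situation in the last part of Theorem~\ref{thm:holder}. There we extend $u$ and $F$ by zero, and $a$ by $\nu I$, for $x\notin\Omega$.

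\subsection{Auxiliary tools}

For $\xi,\xi'\in\R^N$ let
\[
\bb[\xi,\xi']:=\tfrac q{q+1}|\xi|^{q+1}-\pw\xi q\cdot\xi'+\tfrac1{q+1}|\xi'|^{q+1}.
\]
We use the standard equivalences
\begin{equation}\label{alg}
\begin{gathered}
|\pw\xi\gamma-\pw{(\xi')}\gamma|\approx(|\xi|+|\xi'|)^{\gamma-1}|\xi-\xi'|,\\
\big(\pw\xi q-\pw{(\xi')}q\big)\cdot(\xi-\xi')\approx\bb[\xi,\xi']\approx(|\xi|+|\xi'|)^{q-1}|\xi-\xi'|^2,
\end{gathered}
\end{equation}
whose constants are locally uniform in $\gamma,q\in(0,\infty)$. For $\frac14\le r\le1$ and $\gamma\ge1$ we have the parabolic Sobolev inequality
\begin{equation}\label{sob}
\iint_{Q_r}|w|^{2+\frac{2\gamma}n}\le c\Big(\sup_t\int_{B_r}|w|^\gamma\Big)^{\frac2n}\iint_{Q_r}\big(|Dw|^2+|w|^2\big).
\end{equation}

Let $P=\partial_t-\Div(bD\,\cdot\,)$ be a scalar operator on $Q_1$ with bounded, measurable, uniformly elliptic $b$. We need four classical facts; see \cite[Ch.~III]{LSU} for the first two, \cite{Tru} for the third and \cite{GSt} for the fourth.
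\begin{itemize}
\item[(L1)] If $Pw=0$, then $\osc_{Q_\rho}w\le c\rho^{\beta_o}\|w\|_{L^2(Q_1)}$ for $\rho\le\frac12$, with some $\beta_o\in(0,1)$.
\item[(L2)] If $Pw=\Div H+h$ with zero Cauchy--Dirichlet data, then $\|w\|_{L^\infty}\le c(\|H\|_{L^\sigma}+\|h\|_{L^{\sigma/2}})$.
\item[(L3)] If $w\ge0$ and $Pw\ge0$, then $\int_{-9/16}^{-2\rho^2}\int_{B_{3/4}}w\le c(\rho)\inf_{Q_\rho}w$ for $\rho\le\frac14$.
\item[(L4)] There is $s'>2$ such that $|Pw|\le1$ implies $\|Dw\|_{L^{s'}(K)}\le c(K)(1+\|w\|_{L^2})$ for compact $K\subset Q_1$.
\end{itemize}

\begin{lemma}\label{lem:comp}
Let $Q$ be a cylinder. Suppose that $w_j$, $Dw_j$ and $V_j$ are bounded in $L^2(Q)$, that $\partial_ty_j=\Div V_j$, and that $y_j-w_j\to0$ in $L^1(Q)$. Then $(w_j)$ is precompact in $L^1(Q)$.
\end{lemma}

\begin{proof}
Let $\phi_r$ be a mollifier in $x$. For fixed $r$, the sequence $\phi_r*y_j$ is locally bounded in $W^{1,1}$ with respect to $(x,t)$, and hence locally precompact in $L^1$. On compact subsets, $\|w_j-\phi_r*y_j\|_{L^1}\le cr+o(1)$. This gives local precompactness, and the $L^2$-bound gives the claim.
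\end{proof}

\section{Energy estimates}\label{sec:energy}

We start with a chain rule of the type used by Alt \& Luckhaus \cite{AL}.

\begin{lemma}\label{lem:chain}
Let $G\in C^1(\R^N)$ be convex, and suppose that $g(\xi):=DG(\pw\xi q)$ is Lipschitz (locally Lipschitz, if $u$ is bounded). Then
\begin{equation}\label{chain}
\iint G(u)\,\partial_t\psi=\iint V\cdot D\big(g(v)\psi\big)\quad\text{for all }\psi\in C_0^\infty(\Omega_T).
\end{equation}
In the boundary case, $\psi\in C^\infty_0(\R^n\times(0,T))$ is allowed if $g(0)=0$. Moreover, \eqref{chain} holds for every $G\in C_0^\infty(\R^N\setminus\{0\})$.
\end{lemma}

\begin{proof}
We may take $\psi\ge0$. The map $g(v)\psi$ belongs to $L^{q+1}\cap L^2(0,T;W_0^{1,2}(\Omega))$. By convexity and the system,
\begin{align*}
\iint\big[G(u(t+\tau))-G(u(t))\big]\psi&\ge\iint\big[u(t+\tau)-u(t)\big]\cdot g(v)\psi\\
&=-\iint\Big(\int_t^{t+\tau}V\Big)\cdot D\big(g(v)\psi\big).
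\end{align*}
Divide by $\tau$ and let $\tau\to0$ from both sides. For the last claim, note that $G+C|\cdot|^{m+1}$ is convex if $C$ is large.
\end{proof}

Let $h$ be non-decreasing and Lipschitz (locally, if $u$ is bounded) with $h(0)=0$. We apply \eqref{chain} with $G_h(u):=\int_0^{|u|}h(s^m)\,ds$, so that $g(v)=h(|v|)\hat v$. Since $\sum_i\hat v^iD\hat v^i=0$, we have
\[
aDv\cdot Dg(v)=h'\,aD|v|\cdot D|v|+h\,|v|\,aD\hat v\cdot D\hat v ,
\]
where $h$ and $h'$ are evaluated at $|v|$. For $\psi\ge0$, Young's inequality gives
\begin{equation}\label{radial}
\begin{aligned}
&\frac\nu2\iint\Big(h'\big|D|v|\big|^2+h|v||D\hat v|^2\Big)\psi+\iint h\Big(aD|v|+\sum_i\hat v^iF^i\Big)\cdot D\psi\\
&\qquad\le\iint G_h(u)\,\partial_t\psi+\frac1{2\nu}\iint\Big(h'+\frac h{|v|}\Big)|F|^2\psi .
\end{aligned}
\end{equation}
In the boundary case this holds across $\partial\Omega$.

Next, let $v$ be a solution on $Q_1$. Let $\ell$ be a constant vector or, if $a=I$, an affine function of $x$. We use \eqref{chain} with $g(v)=v$ and subtract the system tested with $\ell\psi$. The usual choice of cut-off functions yields the Caccioppoli inequality
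\begin{equation}\label{cacc}
\sup_{-\frac14<t<0}\int_{B_{1/2}}\bb[v,\ell]+\iint_{Q_{1/2}}|D(v-\ell)|^2\le c\iint_{Q_1}\big(\bb[v,\ell]+|v-\ell|^2+|F|^2\big).
\end{equation}

The following fact is essentially known, cf.\ \cite{BDGL,Li}. We include the short proof.

\begin{lemma}\label{lem:bounded}
If $m>\frac{n-2}{n+2}$, weak solutions are locally bounded in $\Omega_T$. In the boundary case they are locally bounded in $\R^n\times(0,T)$.
\end{lemma}

\begin{proof}
After scaling we work on $Q_1$. The condition on $m$ means that $p:=\max\{2,q+1\}$ is less than $p^*:=2+\frac{2(q+1)}n$. For $k\ge1$ put $k_j=(2-2^{-j})k$, $r_j=\frac12(1+2^{-j})$ and
\[
Y_j=\iint_{Q_{r_j}}(|v|-k_j)_+^p,\qquad A_j=\{|v|>k_{j+1}\}\cap Q_{r_j}.
\]
We take $k$ so large that $Y_0\le1$. Below, $C$ does not depend on $j$ or $k$. We have $|A_j|\le\iint_{A_j}|v|^p\le C^{j+1}Y_j$. For $h(s)=(s-k_{j+1})_+$, we have $G_h(u)\le|v|^{q+1}$, and $G_h(u)\ge C^{-j-1}|v|^{q+1}$ where $|v|>k_{j+2}$. Thus \eqref{radial} shows that $w=(|v|-k_{j+2})_+$ satisfies, on $Q_{r_{j+1}}$,
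\[
\sup_t\int w^{q+1}+\iint\big(|Dw|^2+w^2\big)\le C^{j+1}\iint_{A_j}\big(|v|^p+|F|^2\big)\le C^{j+1}Y_j^{1-\frac2\sigma}.
\]
Write $(1-\frac2\sigma)(1+\frac2n)=1+\kappa$, where $\kappa>0$. By \eqref{sob} and H\"older's inequality, $Y_{j+2}\le C^{j+1}Y_j^{1+\kappa p/p^*}$. If $k$ is large, then $Y_0$ is small enough to give $Y_j\to0$. Hence $|v|\le2k$ on $Q_{1/2}$.
\end{proof}

\section{Decay estimates}\label{sec:decay}

In this section the constants depend only on $n,N,m,\nu,L,\sigma$, and on $\gamma_o$ in the boundary case.

\subsection{The non-degenerate case}

\begin{lemma}\label{lem:step}
There are $c,\kappa>0$ and $\beta_o\in(0,1)$ with the following property. Let $v$ be a solution on $Q_1$ with $|v|\le1$, let $e\in\R^N$ with $\frac12\le|e|\le1$, and let $0<\eps\le\eps_o\le1$. If
\[
\fint_{Q_1}|v-e|^2\le\eps^2\quad\text{and}\quad\|F\|_{L^\sigma(Q_1)}\le\eps_o\eps,
\]
then
\[
\fint_{Q_\rho}|v-(v)_\rho|^2\le c\,\eps^2\big(\rho^{2\beta_o}+\rho^{-n-2}\eps_o^\kappa\big)\quad\text{for all }\rho\le\tfrac18 .
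\]
\end{lemma}

\begin{proof}
Norms are taken over $Q_{1/2}$ unless stated otherwise. By \eqref{alg} we have $\bb[v,e]\approx|v-e|^2$. So \eqref{cacc} and \eqref{sob} give
\begin{equation}\label{small}
\|Dv\|_{L^2}+\|v-e\|_{L^{2+4/n}}\le c\eps .
\end{equation}

\emph{Step 1: Scalar equations.} After a rotation of $\R^N$, the vector $e$ points along the first axis. The derivative of $\xi\mapsto\pw\xi q$ at $e$ is then diagonal, with entries $b_1=q|e|^{q-1}$ and $b_i=|e|^{q-1}$ for $i\ge2$. Choose $\chi\in C_0^\infty(B_{1/4}(e))$ with $\chi=1$ on $B_{1/8}(e)$. Fix $i$ and put
\[
y:=\chi(v)\big(u-\pw eq\big)^i .
\]
This is a smooth, compactly supported function of $v$. Taylor's formula gives
\begin{equation}\label{taylor}
|y-b_i(v-e)^i|\le c|v-e|^2,\qquad|Dy-b_iDv^i|\le c|v-e||Dv| .
\end{equation}
Also, $y=G(u)$ with $G\in C_0^\infty(\R^N\setminus\{0\})$. The associated map $g$ is smooth, and $g(e)$ is the $i$-th unit vector. By Lemma~\ref{lem:chain},
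\[
\partial_ty=\Div\Big(\sum_kg^k(v)V^k\Big)-V\cdot Dg(v).
\]
With $P:=\partial_t-\Div(b_i^{-1}aD\,\cdot\,)$, this reads
\[
Py=\Div H+h,\qquad|H|\le c\big(|v-e||Dv|+|F|\big),\qquad|h|\le c\big(|Dv|^2+|F|^2\big).
\]
Let $s'$ be the exponent in (L4) for the adjoint of $P$, and let $s\in(1,2)$ be its conjugate. Since $|v-e|\le2$, we have $\|v-e\|_{L^{2s/(2-s)}}\le c\eps^{(2-s)/s}$. Together with \eqref{small}, this yields
\begin{equation}\label{errors}
\|H\|_{L^s}+\|h\|_{L^1}\le c\,\eps\,\eps_o^{(2-s)/s}.
\end{equation}

\emph{Step 2: Comparison.} Let $\zeta$ be a cut-off function that equals $1$ on $Q_{1/4}$ and vanishes near the parabolic boundary of $Q_{1/2}$. Let $\bar y$ solve
\[
P\bar y=y\,\partial_t\zeta-b_i^{-1}aDy\cdot D\zeta-\Div\big(b_i^{-1}y\,aD\zeta\big)\quad\text{in }Q_{1/2}
\]
with zero Cauchy--Dirichlet data. The right-hand side vanishes on $Q_{1/4}$ and has norm at most $c\eps$ in $L^2(W^{-1,2})$. By the energy estimate, \eqref{sob} and (L1),
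\begin{equation}\label{ybar}
\|\bar y\|_{L^{2+4/n}}\le c\eps,\qquad\osc_{Q_\rho}\bar y\le c\eps\rho^{\beta_o}\quad\text{for }\rho\le\tfrac18 .
\end{equation}
The difference $w:=\zeta y-\bar y$ belongs to $L^2(W_0^{1,2})$, vanishes near the initial time, and satisfies
\[
Pw=\Div(\zeta H)+\zeta h-H\cdot D\zeta .
\]
Let $\psi$ solve the backward problem $P^*\psi=\operatorname{sign}w$ in $Q_{1/2}$ with zero lateral and terminal values, and extend it by zero to $t>0$. By (L2) and (L4), $|\psi|\le c$ and $\|\zeta D\psi\|_{L^{s'}}\le c$. We test the equation for $w$ with $\psi$. This is justified by first mollifying $\psi$ over later times, since $\psi\in L^\infty\cap L^2(W_0^{1,2})$ and $\partial_t\psi\in L^2(W^{-1,2})$. We obtain
\[
\|w\|_{L^1}=\iint\big[(\zeta h-H\cdot D\zeta)\psi-\zeta H\cdot D\psi\big]\le c\big(\|H\|_{L^s}+\|h\|_{L^1}\big).
\]

\emph{Step 3: Conclusion.} Consider $b_i(v-e)^i-\bar y$ on $Q_{1/4}$. Its $L^1$-norm is at most $c\eps\eps_o^{(2-s)/s}$, by Step 2, \eqref{taylor} and \eqref{errors}. Its $L^{2+4/n}$-norm is at most $c\eps$, by \eqref{small} and \eqref{ybar}. By interpolation, its $L^2$-norm is at most $c\eps\eps_o^{\kappa/2}$ for some $\kappa>0$. The oscillation bound in \eqref{ybar} now gives the claim for the component $v^i$.
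\end{proof}

\begin{lemma}\label{lem:eps}
There are $\eps_o,\beta_1\in(0,1)$ and $c$ with the following property. If $v$ is a solution on $Q_1$ with $|v|\le1$, if $\fint_{Q_1}|v-e|^2\le\eps_o^2$ for a unit vector $e$, and if $\|F\|_{L^\sigma(Q_1)}\le\eps_o^2$, then
\[
\fint_{Q_r}|v-(v)_r|^2\le cr^{2\beta_1}\quad\text{for all }r\le1 .
\]
\end{lemma}

\begin{proof}
Fix $\beta_1<\min\{\beta_o,1-\frac{n+2}\sigma\}$. Choose first $\rho$ and then $\eps_o$ so that the bound in Lemma~\ref{lem:step} is at most $\eps^2\rho^{2\beta_1}$. Put $e_0=e$ and $e_j=(v)_{\rho^j}$ for $j\ge1$. As long as $|e_0|,\dots,|e_{j-1}|\ge\frac12$, Lemma~\ref{lem:step} and \eqref{scaling} with $\omega=1$ give
\[
\fint_{Q_{\rho^j}}|v-e_j|^2\le\eps_o^2\rho^{2\beta_1j},\qquad|e_j-e_{j-1}|\le\rho^{-\frac{n+2}2}\eps_o\rho^{\beta_1(j-1)} .
\]
After decreasing $\eps_o$, the increments sum to less than $\frac12$. So the iteration never stops.
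\end{proof}

\subsection{The alternative}

\begin{lemma}\label{lem:alt}
There is $\eta\in(0,\eps_o^2)$ with the following property. Let $v$ be a solution on $\Omega\times(-1,0)$. Suppose that $B_1\subset\Omega$, or that we are in the boundary case with $\rho_o\ge1$. If $|v|\le1$ on $Q_1$ and $\|F\|_{L^\sigma(Q_1)}\le\eta$, then one of the following holds:
\begin{itemize}
\item[(i)] $|v|\le1-\eta$ on $Q_\eta$;
\item[(ii)] $B_{1/4}\subset\Omega$, and $\fint_{Q_{1/4}}|v-e|^2\le\eps_o^2$ for a unit vector $e$.
\end{itemize}
\end{lemma}

\begin{proof}
Otherwise there are solutions $v_j$, with data $a_j,F_j,\Omega_j$, which satisfy the hypotheses for $\eta=1/j$ and violate both (i) and (ii).

\emph{Step 1: $|v_j|\to1$ in $L^1(Q_{3/4})$.} Take $h(s)=4(2s^q-1)_+$ in \eqref{radial}. Then $z_j:=G_h(u_j)=(2|u_j|-1)_+^2$ takes values in $[0,1]$ and satisfies
\[
\partial_tz_j-\Div(b_jDz_j)\le\Div H_j+c|F_j|^2,\qquad|H_j|\le4|F_j| .
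\]
Here $b_j=m\max\{|u_j|,\frac12\}^{m-1}a_j$ is uniformly elliptic. Let $\phi_j$ solve the corresponding equation in $Q_1$ with zero data. By (L2), $\delta_j:=\|\phi_j\|_{L^\infty}\to0$. Thus $1-z_j+\phi_j+\delta_j$ is a non-negative supersolution. Since (i) fails, its infimum over any fixed $Q_\rho$ tends to zero. By (L3), and since $\rho$ is arbitrary, $z_j\to1$ in $L^1(Q_{3/4})$.

\emph{Step 2: $Dv_j\to0$ in $L^2_{\rm loc}(Q_{3/4})$.} Fix $0\le\zeta\in C_0^\infty(Q_{3/4})$ and $p\ge0$. Use \eqref{radial} with $h(s)=s^{p+1}$ and $\psi=\zeta^2$. By Step 1, $G_h(u_j)$ converges to a constant. Therefore
\begin{equation}\label{power}
\frac\nu2\iint|v_j|^p\Big(|Dv_j|^2+p\big|D|v_j|\big|^2\Big)\zeta^2\le2L\iint|v_j|^{p+1}\big|D|v_j|\big|\,\zeta|D\zeta|+o(1).
\end{equation}
The case $p=0$ shows that $\zeta Dv_j$ is bounded in $L^2$. For $p>0$, Young's inequality gives
\[
\limsup_{j\to\infty}\iint|v_j|^p|Dv_j|^2\zeta^2\le\frac cp\iint|D\zeta|^2 .
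\]
Since $|v_j|^{p/2}\to1$ in $L^2$, it follows that $\limsup\|\zeta Dv_j\|_{L^1}\le c(\zeta)p^{-1/2}$. As $p$ is arbitrary, $\zeta Dv_j\to0$ in $L^1$. Now \eqref{power} with $p=0$ gives convergence in $L^2$.

\emph{Step 3: Contradiction.} Suppose there are points $x_j\in B_{1/4}\setminus\Omega_j$ for infinitely many $j$. Thickness and the capacitary Poincar\'e inequality (see \cite[Section 2.3]{MSSS}) give
\[
\int_{B_{1/4}(x_j)}|v_j|^2\le c\int_{B_{1/4}(x_j)}|Dv_j|^2
\]
at almost every time. This contradicts Steps 1 and 2. Hence $B_{1/4}\subset\Omega_j$ for large $j$.

By Step 1, $u_j-v_j\to0$ in $L^1(Q_{1/4})$. We apply Lemma~\ref{lem:comp} on compactly contained subcylinders and use $|v_j|\le1$. Along a subsequence, $u_j$ and $v_j$ converge in $L^2(Q_{1/4})$ to the same map $e$, with $|e|=1$. By Step 2 and the system, $De=0$ and $\partial_te=0$. So (ii) holds for large $j$, a contradiction.
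\end{proof}

\section{Proof of H\"older continuity}\label{sec:holder}

We now prove Theorem~\ref{thm:holder}. By assumption or by Lemma~\ref{lem:bounded}, $v$ is bounded near $K$. After one scaling \eqref{scaling} with small $r$, the hypotheses of Lemma~\ref{lem:alt} hold on $Q_1(z_o)$ for every $z_o$ in a neighbourhood of $K$. Fix such a point and move it to the origin.

Put $\rho=\eta^2$ and choose $\kappa>0$ so small that
\[
\rho^\kappa\ge1-\eta,\qquad\kappa|q-1|(n+6)\le2\beta_1,\qquad\kappa\big(1+\tfrac{q-1}\sigma\big)\le1-\tfrac{n+2}\sigma .
\]
In particular $\kappa|q-1|\le1$. Define
\[
r_j=\rho^j,\qquad\omega_j=r_j^\kappa,\qquad\mathcal Q_j=B_{r_j}\times(-\omega_j^{q-1}r_j^2,0).
\]
Suppose that $|v|\le\omega_j$ on $\mathcal Q_j$, which is true for $j=0$. The scaling \eqref{scaling} with $(r_j,\omega_j)$ does not increase $\|F\|_{L^\sigma}$. It maps $\mathcal Q_j$ onto $Q_1$ and $\mathcal Q_{j+1}$ into $Q_\eta$. So Lemma~\ref{lem:alt} applies, and (i) yields $|v|\le\omega_{j+1}$ on $\mathcal Q_{j+1}$.

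Let $J$ be the first index at which (i) fails. If there is none, set $J=\infty$ and $r_J=0$. Let $0<r\le1$.

If $r>r_J^2$, choose $j<J$ with $r_{j+1}^2<r\le r_j^2$. Then $Q_r\subset\mathcal Q_j$, so $|v|\le\omega_j\le cr^{\kappa/2}$ on $Q_r$.

If $r\le r_J^2$, we use (ii) and Lemma~\ref{lem:eps}, rescaled to $Q_{1/4}$. For all $R\le r_J$, the mean square oscillation of $v$ on $B_R\times(-\omega_J^{q-1}R^2,0)$ is at most $c(R/r_J)^{2\beta_1}$. Put $\theta=\omega_J^{|q-1|/2}\ge r_J$ and $R=r/\theta$. This cylinder contains $Q_r$, and its measure is at most $\theta^{-n-4}|Q_r|$. Hence
\[
\fint_{Q_r}|v-(v)_r|^2\le c\,\theta^{-n-6}\Big(\frac r{r_J}\Big)^{2\beta_1}\le c\,r_J^{-\beta_1}r^{\beta_1}\le c\,r^{\beta_1/2}.
\]

In both cases $\fint_{Q_r}|v-(v)_r|^2\le cr^{2\alpha}$, with $\alpha=\min\{\kappa/2,\beta_1/4\}$. Campanato's characterization of H\"older continuity, for the parabolic metric, gives \eqref{holder}.\qed

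\section{Gradient estimates}\label{sec:grad}

\subsection{Proof of Theorem \ref{thm:four}}

Here $q<1$. We work in a compactly contained subcylinder, on which $v$ is bounded and satisfies \eqref{holder}. Put $y=\pw v{(q+1)/2}$ and $\vartheta=\frac{2q}{1+q}<1$, and write $\delta_\tau w=w(\cdot,t+\tau)-w(\cdot,t)$. By \eqref{alg},
\begin{equation}\label{diffs}
\delta_\tau u\cdot\delta_\tau v\approx|\delta_\tau y|^2,\qquad|\delta_\tau v|\le c|\delta_\tau y|,\qquad|\delta_\tau u|\le c|\delta_\tau y|^\vartheta .
\end{equation}
The time average $v_\tau=\frac1\tau\int_t^{t+\tau}v$ solves
\begin{equation}\label{elliptic}
\Delta v_\tau=\delta_\tau u/\tau .
\end{equation}
We test this with $\zeta^2\partial_tv_\tau=\zeta^2\delta_\tau v/\tau$, where $\zeta$ is a cut-off function. This gives
\[
\iint\zeta^2\frac{\delta_\tau u\cdot\delta_\tau v}{\tau^2}\le\iint|Dv_\tau|^2\zeta|\partial_t\zeta|+2\iint\zeta|D\zeta||Dv_\tau|\frac{|\delta_\tau v|}\tau .
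\]
By \eqref{diffs} and Young's inequality, $\partial_ty\in L^2_{\rm loc}$.

Restrict $|\partial_ty|$ to a smaller cylinder and apply the maximal operator, first in $t$ and then in $x$. Adding $1$, we get a function $M\in L^2_{\rm loc}$ with $M\ge1$. At almost every point $(x,t)$ of a still smaller cylinder,
\begin{equation}\label{max}
\fint_{B_r(x)}|\delta_{\tau}y(\cdot,t)|\le c\tau M(x,t)\quad\text{for all }0<r,\tau\le r_o,
\end{equation}
where $r_o\le1$ is a fixed small number.

Let $\phi\in C_0^\infty(B_1)$ be a radial mollifier, and let $\phi_r=r^{-n}\phi(\cdot/r)$. The function $\phi_{1/2}-\phi$ is radial and has mean zero. So it equals $\Delta\Gamma$ for some $\Gamma\in C_0^\infty(B_1)$, and
\[
d_r:=D(\phi_{r/2}-\phi_r)*v=D(\phi_{r/2}-\phi_r)*(v-v_\tau)+r^2D\Gamma_r*\Delta v_\tau .
\]
By \eqref{diffs}, \eqref{elliptic}, \eqref{max} and Jensen's inequality,
\[
|d_r|\le c\Big(\frac{\tau M}r+\frac r\tau(\tau M)^\vartheta\Big).
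\]
At the given point we choose $\tau=r^{1+q}M^{(q-1)/2}\le r$. Using also \eqref{holder}, we obtain
\[
|d_r|\le c\min\big\{r^qM^{\frac{1+q}2},\,r^{\alpha-1}\big\}.
\]
Since $Dv=D\phi_{r_o}*v+\sum_{j\ge0}d_{2^{-j}r_o}$ almost everywhere, summation gives
\[
|Dv|\le cM^{\frac{(1+q)(1-\alpha)}{2(1+q-\alpha)}}=cM^{2/s}.
\]
The right-hand side belongs to $L^s_{\rm loc}$.\qed

\begin{remark}\label{rem:sharp}\upshape
Consider a self-similar solution that depends on $k$ space variables $\bar x$,
\begin{equation}\label{ss}
v=|t|^{\alpha b}f\big(\sqrt{qb}\,|\bar x||t|^{-b}\big),\qquad t<0,\qquad\tfrac1b=2+\alpha(q-1)>0,
\end{equation}
with $f$ non-constant and $0<\alpha<1$. Integrating over $|\bar x|\le C|t|^b$, we see that $Dv\notin L^s$ near the origin if $s(1-\alpha)\ge k+\frac1b$. For $k=2$ and $m>1$, the focusing solution of \cite{AG} has this form. It is locally bounded and continues past $t=0$, and its exponent $\alpha$ tends to $0$ as $m\to\infty$ by \cite{AGV}. Hence every fixed $s>4$ fails for large $m$.
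\end{remark}

\subsection{Proof of Theorem \ref{thm:grad}}

Let $s=2+\frac1n$. For an affine map $\ell=\ell(x)$ write $\|\ell\|_r=|\ell(0)|+r|D\ell|$. The point of the next lemma is that $\delta$ does not depend on the ratio between $\eps$ and the size of $\ell$.

\begin{lemma}\label{lem:flat}
There are $\rho\in(0,\frac18]$, $\delta\in(0,\frac12]$ and $c_1$, depending only on $n,N,\beta$, with the following property. Let $|q-1|\le\delta$ and $a=I$, and let $v$ be a bounded solution on $Q_1$. Suppose that $\ell$ is affine, $\eps>0$, and
\[
\|\ell\|_1+\eps=1,\qquad\fint_{Q_1}|v-\ell|^s\le\eps^s,\qquad|F|\le\delta\eps .
\]
Then there is an affine map $\ell'$ with $\|\ell'-\ell\|_1\le c_1\eps$ and
\[
\fint_{B_\rho\times(-\theta\rho^2,0)}|v-\ell'|^s\le(\rho^{1+\beta}\eps)^s\quad\text{for all }\theta\in[\tfrac12,2].
\]
\end{lemma}

\begin{proof}
Let $w$ be caloric in $Q_{1/2}$ with $\iint|w|^s\le|Q_1|$, and put $\ell_w(x)=w(0,0)+Dw(0,0)x$. Then $\|\ell_w\|_1\le c_1$, and $|w-\ell_w|\le c_1\rho^2$ on $B_\rho\times(-2\rho^2,0)$ for $\rho\le\frac18$. Fix $\rho$ with $c_1\rho^2\le\frac12\rho^{1+\beta}$.

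Suppose that the lemma fails along a sequence $\delta\to0$. We omit the index and write $d=|q-1|$. It suffices to show that a subsequence of $w:=(v-\ell)/\eps$ converges in $L^s(Q_{1/2})$ to a caloric map $w_\infty$. Indeed, $\ell'=\ell+\eps\ell_{w_\infty}$ then gives a contradiction.

Put $\lambda=|\ell|+\eps\le1$. Either $\eps\ge\frac12$ or $\|\ell\|_1\ge\frac12$, so $\int_{B_1}\lambda^{-1/2}\le c$. The function $W=|v|+|\ell|$ satisfies
\[
\tfrac12\lambda\min\{1,|w|\}\le W\le3\max\{1,|w|\}.
\]
By \eqref{alg}, $\eps^{-2}\bb[v,\ell]\approx W^{q-1}|w|^2$. Consequently
\[
c^{-1}\lambda^d|w|^{2-d}\mathbf 1_{\{|w|\ge1\}}\le\eps^{-2}\bb[v,\ell]\le c\lambda^{-d}\big(1+|w|^{2+d}\big).
\]
Since $s>2$, the right-hand side is bounded in $L^1(Q_1)$ for small $d$. We also have $|w|\le\lambda^d|w|^{2-d}+\lambda^{-d/(1-d)}$. Hence \eqref{cacc} bounds $Dw$ in $L^2(Q_{1/2})$ and $w$ in $L^\infty(-\frac14,0;L^1(B_{1/2}))$. By \eqref{sob}, $w$ is bounded in $L^{2+2/n}(Q_{1/2})$.

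The map $y=(\pw vq-\pw\ell q)/\eps$ solves $\partial_ty=\Delta w+\Div(F/\eps)$. It is bounded in $L^2$, because $|y|\le c\lambda^{-d}(1+|w|^{1+d})$. We claim that $y-w\to0$ uniformly on $\{|w|\le K,\ \lambda\ge1/K\}$, for each $K\ge1$.
\begin{itemize}
\item If $\eps\ge\frac1{4K^2}$, this holds because $\pw\xi q\to\xi$ uniformly on bounded sets.
\item Otherwise the segment from $\ell$ to $v$ lies in $\{\frac1{2K}\le|\xi|\le2\}$. There the derivative of $\xi\mapsto\pw\xi q$ tends uniformly to $I$.
\end{itemize}
The complement of this set has uniformly small measure for large $K$. Thus $y-w\to0$ in $L^1$. By Lemma~\ref{lem:comp} and $s<2+\frac2n$, a subsequence of $w$ converges in $L^s(Q_{1/2})$. The limit is caloric.
\end{proof}

We decrease $\delta$ so that $((1+c_1)\rho^{-2})^\delta\le2$. We take $m$ so close to $1$ that $|q-1|\le\delta$ and $m>\frac{n-2}{n+2}$. Then $v$ is continuous by Theorem~\ref{thm:holder}. After a scaling, $|v|\le1$ and $|F(x,t)-F(x',t)|\le\delta|x-x'|^\beta$ on $Q_1(z)$, for all points $z$ under consideration.

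Fix $z$ and move it to the origin. We may subtract $F(0,t)$ from $F$. Put $r_j=\rho^j$, $\eps_j=r_j^{1+\beta}$ and $\ell_0=0$. We construct affine maps $\ell_j$ such that, with
\[
\omega_j=\|\ell_j\|_{r_j}+\eps_j,\qquad\mathcal Q_j=B_{r_j}\times(-\omega_j^{q-1}r_j^2,0),
\]
we have
\begin{equation}\label{iter}
\fint_{\mathcal Q_j}|v-\ell_j|^s\le\eps_j^s,\qquad\|\ell_{j+1}-\ell_j\|_{r_j}\le c_1\eps_j .
\end{equation}
Given $\ell_j$, we rescale by $(r_j,\omega_j)$ and apply Lemma~\ref{lem:flat} with $\eps=\eps_j/\omega_j$. This defines $\ell_{j+1}$ and gives the second estimate. It follows that $\omega_{j+1}/\omega_j$ and its inverse are at most $(1+c_1)\rho^{-2}$. So $\theta=(\omega_{j+1}/\omega_j)^{q-1}$ lies in $[\frac12,2]$, and the first estimate holds for $j+1$.

The cylinders $\mathcal Q_j$ are nested and shrink to $z$, and their heights are at least $r_j^3$. The maps $\ell_j$ converge to an affine map $\ell_z$, and $\|\ell_z-\ell_j\|_{r_j}\le c\eps_j$. By continuity, $\ell_z$ agrees with $v$ at $z$.

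Now consider two points with $|x-x'|\le r_j/2$ and $|t-t'|\le r_j^3/2$. We mark the objects belonging to $z'$ by a prime. Let $K\ge1$ be the ratio of the larger to the smaller of $\omega_j$ and $\omega_j'$. The intersection of $\mathcal Q_j$ and $\mathcal Q_j'$ contains a cylinder of radius $r_j/2$ that fills a fraction at least $c^{-1}K^{-\delta}$ of each. So \eqref{iter} gives
\[
\|\ell_j-\ell_j'\|_{r_j}\le cK^\delta\eps_j .
\]
By the definition of $\omega_j$ and $\omega_j'$, this implies $K\le cK^\delta$. Hence $K\le c$, and $\|\ell_z-\ell_{z'}\|_{r_j}\le cr_j^{1+\beta}$. For $t=t'$ this shows that $v(\cdot,t)$ is differentiable with $Dv(z)=D\ell_z$. In general it gives $|Dv(z)-Dv(z')|\le cr_j^\beta$, which is the claim.\qed

\section{Solutions with unbounded gradient}\label{sec:blow}

In this section we prove Theorem~\ref{thm:blow}. Now $q>1$, and we put $\mu=\frac2{q-1}=\frac{2m}{1-m}$. For $n\le4$ we construct a solution in two variables. Since $\mu(1+\mu)\le4m/(1-m)^2$, it suffices to treat a number $\alpha_o\le1$ such that
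\begin{equation}\label{cases}
n=2\ \text{ and }\ \alpha_o\ge12\mu,\qquad\text{or}\qquad n\ge5\ \text{ and }\ \alpha_o\ge\frac{50\mu(1+\mu)}n .
\end{equation}

\subsection{The profile equation}

The function \eqref{ss} solves \eqref{model} if
\begin{equation}\label{ode}
f''+\frac{n-1}rf'=|f|^{q-1}(rf'-\alpha f),\qquad f(0)=1,\quad f'(0)=0 .
\end{equation}
The integrated form is
\[
f'=\frac rq\pw fq-\Big(\alpha+\frac nq\Big)r^{1-n}\int_0^r\rho^{n-1}\pw fq\,d\rho .
\]
Its nonlinearity is $C^1$. So there is a unique maximal solution, and it depends continuously on $\alpha\in[0,1]$. For $\alpha=0$ it is $f\equiv1$.

Let $\alpha>0$. Then $f'<0$ for $r>0$, up to and including the first zero of $f$. We write a dot for $r\frac d{dr}$, and we put
\[
X=r^2|f|^{q-1},\qquad Z=\dot f/f,\qquad Y=-Z .
\]
Before the first zero, $X$ and $Y$ start from $0$, are positive, and satisfy
\begin{equation}\label{inner}
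\dot Y=X(Y+\alpha)+Y(Y-n+2),\qquad\dot X=2(1-Y/\mu)X .
\end{equation}
Where $\dot Y=0$ we have $\ddot Y=\dot X(Y+\alpha)$. Since $\dot Y>0$ for small $r$, this persists as long as $Y<\mu$. If $Y$ exceeds $n-2$, then it increases to infinity at a finite radius, which is a zero of $f$.

We call $\alpha$ \emph{admissible} if $f$ has a zero and $\dot Y>0$ before the first zero. By the remarks just made, this is an open condition. If $n=2$, every $\alpha$ is admissible. After the first zero, $Z$ decreases from $+\infty$, and
\begin{equation}\label{outer}
\dot Z=X(Z-\alpha)-Z(Z+n-2),\qquad\dot X=2(1+Z/\mu)X .
\end{equation}
An admissible $\alpha$ is of exactly one of three types:
\begin{itemize}
\item[(A)] $\dot Z$ vanishes before $Z$ reaches $\alpha$;
\item[(B)] $Z$ reaches $\alpha$, and $\dot Z<0$ until then;
\item[(C)] $Z>\alpha$ and $\dot Z<0$ on the whole remaining interval of existence.
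\end{itemize}
In case (A) we have $\ddot Z=\dot X(Z-\alpha)>0$ at the first zero of $\dot Z$. In case (B) we have $\dot Z=-\alpha(\alpha+n-2)<0$ where $Z=\alpha$. So (A) and (B) are open conditions.

In case (C), $Z$ stays bounded as $r$ increases. Thus $f$ is global and $X\ge cr^2$ for large $r$. From $\dot Z<0$ and \eqref{outer} we get $0<Z-\alpha\le Cr^{-2}$. Therefore
\begin{equation}\label{asym}
r^{-\alpha}f(r)\to-A'\in(-\infty,0),\qquad|f'(r)|\le Cr^{\alpha-1}\qquad\text{as }r\to\infty .
\end{equation}
Our aim is to find an exponent of type (C).

We will use the following normalization. Given $r_1$ before the first zero, put $h=f/f(r_1)$, $P=-\dot h$ and $X_1=X(r_1)$. While $P>0$, we can regard $P$ as a function of $h$, and
\begin{equation}\label{Ph}
-\frac{dP}{dh}=X\Big(1+\frac{\alpha h}P\Big)-(n-2),\qquad X=X_1\Big(\frac r{r_1}\Big)^2|h|^{q-1}.
\end{equation}

\subsection{The shooting argument}

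\begin{lemma}\label{lem:small}
All sufficiently small $\alpha>0$ are admissible and of type \textup{(A)}.
\end{lemma}

\begin{proof}
Let $\Lambda=\Lambda(n,q)$ be large. For small $\alpha$ we have $X\ge\Lambda$ at $r=\sqrt{2\Lambda}$, and $Y<\mu$ up to that radius. While $Y<\mu$, the function $X$ increases and $\dot Y\ge(\Lambda-n)Y$. So $Y$ reaches $\mu$ at a radius $r_1$ with $X_1\ge\Lambda$.

Put $p=X_1/q-n$. For $0\le h\le1$, \eqref{Ph} gives $P\ge\mu+p(1-h)$, so $f$ has a zero. We have $X\ge2^{1-q}X_1>n$ for $h\ge\frac12$, and $Y=P/h\ge p/2>n$ for $0<h\le\frac12$. By \eqref{inner}, $\dot Y>0$ throughout. Thus $\alpha$ is admissible.

Suppose $\alpha$ is of type (B) or (C). Then $Z$ decreases through the value $2$, and at that point \eqref{outer} gives $X<2n$. On the other hand, \eqref{Ph} gives $P\ge p-(n-2)|h|$ while $Z=P/|h|>\alpha$. At $Z=2$ this means $|h|\ge p/n\ge1$. So $X\ge X_1>2n$, a contradiction.
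\end{proof}

\begin{lemma}\label{lem:large}
If $n=2$, then $\alpha_o$ is of type \textup{(B)}. If $n\ge5$, then $\alpha_o$ is not admissible.
\end{lemma}

\begin{proof}
We write $\alpha=\alpha_o$.

\emph{The case $n=2$.} By \eqref{inner}, $\frac{dX}{dY}\le\frac2\alpha(1-Y/\mu)_+$. So $X\le\mu/\alpha$ before the first zero. Let $r_1$ be the radius where $Y=2\mu$. Consider the maximal interval to the right of $r_1$ on which $P+\alpha h>0$ and $h>-\frac14$.

On this interval $P$ increases from $2\mu$. Hence $\log(r/r_1)\le\frac{1-h}{2\mu}$, and the interval is bounded. Since $|h|\le e^{h-1}$ on $[-\frac14,1]$, we obtain
\[
X\le\frac\mu\alpha\,e^{-(1-h)/\mu}.
\]
Integrating \eqref{Ph} gives
\[
P\le2\mu+\frac{\mu^2}\alpha\Big(1+\frac\alpha{2\mu}\Big)<3\mu\le\frac\alpha4 .
\]
So the interval ends with $P+\alpha h=0$, that is, with $Z=\alpha$. On the part where $h<0$ we have $X\le e^{-1/\mu}<\mu<Z$. By \eqref{outer}, $\dot Z<0$ there. This is type (B).

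\emph{The case $n\ge5$.} Suppose that $\alpha$ is admissible. Put $S=X(Y+\alpha)/Y$ and $U=\dot Y/Y=S+Y-n+2$. Both are positive before the first zero, and $U\to2$ as $r\to0$. By \eqref{inner},
\begin{equation}\label{U}
\dot U=YU+S\Big(2-\frac{2Y}\mu-\frac{\alpha U}{Y+\alpha}\Big).
\end{equation}
The function $E=U-2-2Y/\alpha$ tends to $0$ as $r\to0$, and
\[
\dot E=\Big(1-\frac2\alpha\Big)YU-\frac{2SY}\mu-\frac{\alpha SE}{Y+\alpha}.
\]
This is negative wherever $E\ge0$, so $E\le0$. In particular, $U\le U_o:=2+4\mu/\alpha$ at $Y=2\mu$.

By \eqref{cases} and $\alpha\le1$,
\[
n-4\ge\frac n5\ge\frac{10\mu(1+\mu)}\alpha\ge6\mu+\frac{4\mu(1+2\mu)}\alpha .
\]
This says that $n-2-2\mu-U_o\ge2\mu U_o$. For $2\mu\le Y\le2\mu+U_o$ we therefore have $S>n-2-Y\ge2\mu U_o$, and \eqref{U} gives
\[
\frac{dU}{dY}\le1-\frac S{\mu U}\le1-\frac{2U_o}U .
\]
So $U$ decreases with slope at most $-1$, and $U\le0$ at $Y=2\mu+U_o$. This is a contradiction.
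\end{proof}

\begin{lemma}\label{lem:limit}
If $\alpha_j\to\alpha>0$ and each $\alpha_j$ is of type \textup{(A)}, then $\alpha$ is admissible.
\end{lemma}

\begin{proof}
We may assume $n\ge5$. For the limit solution, $\dot Y\ge0$ while $f>0$. At a zero of $\dot Y$ we would have $\ddot Y=0$, hence $\dot X=0$. This is an equilibrium of \eqref{inner}, which cannot be reached at a finite radius. So $\dot Y>0$.

Suppose that $f$ has no zero. Then $f$ is global and $Y$ increases to a limit $Y_\infty\le n-2$. We cannot have $X\to\infty$, since then $\dot Y\to\infty$. Hence $Y_\infty\ge\mu$.

If $Y_\infty=\mu$, then $(X,Y)$ converges monotonically to an equilibrium $(X_*,\mu)$ with $X_*>0$. The linearization there has determinant $2X_*(\mu+\alpha)/\mu>0$. Since the orbit converges without winding, both eigenvalues are real and negative. This sink persists for nearby exponents and attracts their orbits too. So the profile for $\alpha_j$ has no zero for large $j$, a contradiction.

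If $Y_\infty>\mu$, then $X\to0$. Let $f_j$ be the profile for $\alpha_j$. Let $r_j$ be the radius at which its $Y$ equals $n-1$, and let $X_j$ be the value of its $X$ there. Since $X$ decreases once $Y>\mu$, we have $X_j\to0$. The function $f_j(r_jr)/f_j(r_j)$ solves the differential equation in \eqref{ode} with the right-hand side multiplied by $X_j$. So it converges in $C^2_{\rm loc}[1,\infty)$ to
\[
1-\tfrac{n-1}{n-2}\big(1-r^{2-n}\big).
\]
This function has a simple zero, after which $\dot Z=-Z(Z+n-2)<0$ and $Z\to0$. Hence $\alpha_j$ is of type (B) for large $j$, again a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:blow}}

Let $\alpha$ be the supremum of the exponents of type (A) in $(0,\alpha_o)$. By Lemmas~\ref{lem:small} and~\ref{lem:limit}, it is positive and admissible. It is not of type (B), because (B) is open. So $\alpha<\alpha_o$ by Lemma~\ref{lem:large}. Since (A) is open, $\alpha$ is not of type (A) either. Thus it is of type (C).

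Define $v$ by \eqref{ss}. By \eqref{asym},
\[
|v|\le C(|\bar x|+|t|^b)^\alpha,\qquad|Dv|\le C|\bar x|^{\alpha-1},
\]
and $v(x,t)\to-A|\bar x|^\alpha$ locally uniformly as $t\uparrow0$, for some $A>0$. So $u=\pw vq$ is a bounded weak solution in $B_1\times(-1,0)$.

The limit $-A|\bar x|^\alpha$ is bounded and belongs to $W^{1,2}(B_1)$. We continue $v$ to $0<t<1$ by solving the Cauchy--Dirichlet problem with this function as initial and lateral datum \cite{AL}. The continuation is bounded by the maximum principle, and the two pieces form a weak solution in $B_1\times(-1,1)$. The last assertion of the theorem follows from Remark~\ref{rem:sharp}.\qed

\end{document}
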